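\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Sb}{\mathcal{S}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{\Large Closing of minimal laminations and\\ Ma\~n\'e's conjecture on the two-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Ma\~n\'e's conjecture on the two-dimensional torus in the smooth topology. For every smooth Tonelli Lagrangian and every $2\leq k\leq\infty$, the potentials for which the Aubry set is a single hyperbolic equilibrium or periodic orbit form an open and dense subset of $C^k(\T^2)$. This was known for $k=2$.

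We first use the near-periodicity of Birkhoff sequences to bound the cost of closing a quasi-periodic minimizer. The bound implies that a Mather set that cannot be closed by small potentials is a smooth torus. We then show that the rotation number of a smooth torus can always be changed.
\end{abstract}

\section{Introduction}
This paper concerns the action minimizing solutions of Euler-Lagrange equations of the form
\begin{align}\label{EL}
\frac{d}{dt}\p_vL(x,\dot x)=\p_xL(x,\dot x)-dV(x)\quad\mbox{for}\ x\in\T^2=\R^2/\Z^2\, .
\end{align}
Here $L:\T^2\times\R^2\to\R$ is a {\it Tonelli Lagrangian}: it is $C^\infty$, it grows superlinearly in $v$, and $\p_v^2L$ is positive definite. We regard $L$ as fixed and the {\it potential} $V:\T^2\to\R$ as a parameter. A typical example is $L=\frac12|v|^2-a(x)\cdot v-U(x)$, which describes a particle in a periodic electric and magnetic field.

Aubry-Mather theory associates to (\ref{EL}) the invariant measures that minimize the average of $L-V$. They are carried by a compact invariant Lipschitz graph, the {\it Aubry set}. On $\T^2$, an ergodic minimizing measure is supported on a {\it closed orbit} (by which we mean an equilibrium or a periodic orbit), or on a foliation or lamination with an irrational rotation number.

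Ma\~n\'e \cite{Mane96,Mane97} proved that on any closed manifold the minimizing measure is unique for a $C^\infty$-generic potential, and he conjectured that it is generically supported on a closed orbit. The progress on this conjecture has mostly been in weak topologies. Figalli and Rifford \cite{FR} closed Aubry sets by $C^1$-small potentials, and by $C^2$-small ones when a sufficiently smooth critical subsolution exists. On surfaces, Contreras, Figalli and Rifford \cite{CFR} showed that Aubry sets are $C^2$-generically hyperbolic, after which Contreras \cite{Contreras} obtained the conjecture in the $C^2$-topology. In the smooth topology, Massart \cite{Massart} proved a version for surfaces in which one may also vary the cohomology class, that is, add a small closed one-form to $L$.

On the torus a closed one-form moves the rotation number monotonically, but a potential has no such property. Its effect involves small divisors. Moreover, little is known about the set that must be perturbed. It may be a KAM torus or a hyperbolic lamination, and the recent examples for smooth twist maps in \cite{Jacobi,Wang} indicate that it need not be either. Our first main result is a closing theorem that requires no information about this set:

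\begin{theorem}\label{th1}
Let $L$ be a Tonelli Lagrangian on $\T^2$, let $k\geq2$ be an integer and let $r>0$. There is a $V\in C^\infty(\T^2)$ with $\|V\|_{C^k}<r$ for which $L-V$ has a minimizing measure supported on a closed orbit.
\end{theorem}

\noindent The proof starts from the idea by which Mramor and Rink \cite{MR} extended Mather's estimate \cite{Mather87} for the Peierls barrier. By the pigeonhole principle, a Birkhoff sequence is somewhere very close to its translate by an approximate period $q$, and at that place it can be cut and made periodic at small cost. We spread this cut over a long segment and obtain a cost of order $q^{-9/4}$. Any exponent larger than $2$ would suffice for what follows.

Assuming that Theorem \ref{th1} fails, we use this estimate to ``differentiate the minimizing measure with respect to the rotation number''. The result is a nonzero invariant distribution on phase space whose projection to $\T^2$ vanishes. We show that a minimal Lipschitz graph can only carry such a distribution if it is a smooth torus, and a smooth torus can be perturbed explicitly.

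Together with known results on hyperbolicity, Theorem \ref{th1} yields our second main result, which is Ma\~n\'e's conjecture on $\T^2$:

\begin{theorem}\label{th2}
Let $L$ be a Tonelli Lagrangian on $\T^2$ and let $2\leq k\leq\infty$. The potentials $V$ for which the Aubry set of $L-V$ is a single hyperbolic closed orbit form an open and dense subset of $C^k(\T^2)$.
\end{theorem}

\noindent As usual, a periodic orbit is called hyperbolic if it is so within its energy level. Replacing $L$ by $L-\xi\cdot v$, one obtains the same statement in every prescribed cohomology class $\xi\in\R^2$. To our knowledge, both theorems are new for all $k\geq3$. We make no claim about other manifolds or about the analytic topology.

\section{Aubry-Mather theory}
This section collects the classical material that we need. All potentials are smooth until we come to the proof of Theorem \ref{th2}.

\subsection{Minimizing measures}
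A probability measure $\mu$ on $\T^2\times\R^2$ is {\it closed} if $\int|v|\,d\mu<\infty$ and $\int df(x)v\,d\mu=0$ for all $f\in C^\infty(\T^2)$. The time average along a closed curve is an example. The {\it rotation vector} of $\mu$ is $\rho(\mu):=\int v\,d\mu$. We set
$$c(V):=-\min_{\mu\ {\rm closed}}\int(L-V)\,d\mu\, ,\qquad\mbox{so that}\quad|c(V)-c(V')|\leq\|V-V'\|_{C^0}\, .$$
The measures attaining the minimum are called {\it minimizing}, and the closure of the union of their supports is the {\it Mather set}. The {\it action} of a curve $\gamma:[a,b]\to\T^2$ is
$$A_V(\gamma):=\int_a^b\big(L(\gamma,\dot\gamma)-V(\gamma)+c(V)\big)\,dt\, .$$
A function $u:\T^2\to\R$ is {\it dominated} if the {\it defect} $A_V(\gamma)-u(\gamma(b))+u(\gamma(a))$ of every curve is nonnegative. Defects add up under concatenation, and the defect of a closed curve is its action. A curve is {\it calibrated} by $u$ if all its segments have defect zero. We write $E:=\p_vL\cdot v-L$ for the energy of $L$, and $H(x,P)$ for its Legendre transform.

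The following facts can be found in \cite{CIbook,Fathi,Mane96,Mather91}.

\begin{proposition}\label{classical}\mbox{}
\begin{itemize}
\item[(a)] Minimizing measures exist and are invariant under (\ref{EL}).
\item[(b)] Dominated functions exist, and their Lipschitz constants are bounded in terms of $L$ and $\|V\|_{C^0}$. Calibrated curves solve (\ref{EL}) and satisfy $E+V=c(V)$.
\item[(c)] Every dominated function calibrates the orbits in the Mather set. Conversely, an invariant probability measure that is carried by the calibrated orbits of a dominated function is minimizing.
\item[(d)] The function $\alpha(\xi):=-\min_\mu\int(L-\xi\cdot v)\,d\mu$ is convex. Its subdifferential at $0$ consists of the rotation vectors of the minimizing measures of $L$.
\end{itemize}
\end{proposition}

\subsection{A Lipschitz estimate}
We need Mather's graph theorem for orbits that are only nearly calibrated. The usual proof \cite{Fathi} applies.

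\begin{lemma}\label{graph}
Let $\|V\|_{C^2}\leq1$ and let $u$ be dominated. Let $\gamma_1,\gamma_2:[-1,1]\to\T^2$ be solutions of (\ref{EL}) with $E+V=c(V)$ and with defects at most $J\leq1$. Then
$$|\dot\gamma_1(0)-\dot\gamma_2(0)|\leq C\big({\rm dist}(\gamma_1(0),\gamma_2(0))+\sqrt J\,\big)\, ,$$
where $C$ depends only on $L$.
\end{lemma}
\begin{proof}
Lift the curves so that the points $x_i:=\gamma_i(0)\in\R^2$ are as close as possible, and put $P_i:=\p_vL(x_i,\dot\gamma_i(0))$. For bounded $y\in\R^2$, the action of $\gamma_i(t)+(1-|t|)y$ exceeds that of $\gamma_i$ by $P_i\cdot y+O(|y|^2)$ on $[-1,0]$, and by $-P_i\cdot y+O(|y|^2)$ on $[0,1]$. Since $u$ is dominated,
\begin{align}\label{taylor}
|u(x_i+y)-u(x_i)-P_i\cdot y|\leq C|y|^2+J\, .
\end{align}
Expanding $u(x_1+y)-u(x_1)$ once around $x_1$ and once around $x_2$, we find $|(P_1-P_2)\cdot y|\leq C|y|^2$ whenever $|x_1-x_2|+\sqrt J\leq|y|\leq2$. This bounds $|P_1-P_2|$, and the lemma follows from $\dot\gamma_i(0)=\p_PH(x_i,P_i)$.
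\end{proof}

\subsection{The Birkhoff property}\label{birkhoffsection}
By Lemma \ref{graph}, the Mather set is the graph of a Lipschitz vector field on a compact subset of $\T^2$. This field extends to all of $\T^2$, so the theory of flows on surfaces applies, see \cite{KH} (Chapters 11 and 14).

\begin{proposition}\label{section}
Suppose that the Mather set of $L-V$ contains no closed orbit. Then it is a minimal set, there is only one minimizing measure $\mu_V$, and the components of $\rho(\mu_V)$ are rationally independent. Moreover, there is a smooth noncontractible simple closed curve $\Sigma\subset\T^2$ that every half-orbit in the Mather set crosses, transversally and always in the same direction.
\end{proposition}
\begin{proof}
The Mather set contains a recurrent orbit that is not closed, and such an orbit meets a closed transversal $\Sigma$. This curve is crossed repeatedly in one direction, so its complement is connected and hence an annulus. By the Poincar\'e-Bendixson theorem, no half-orbit in the Mather set stays in this annulus. Disjoint arcs across an annulus are cyclically ordered, so the return map of the Mather set to $\Sigma$ extends to an orientation preserving circle homeomorphism. It has a closed invariant set without periodic points, and hence an irrational rotation number. Such a homeomorphism is uniquely ergodic, and the support of its invariant measure is minimal. The claims follow.
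\end{proof}

\noindent After a change of basis of $\Z^2$, the lifts of $\Sigma$ are the curves $\Sigma_j=\varsigma(\R)+(j,0)$, where $\varsigma(x+1)=\varsigma(x)+(0,1)$, and the orbits cross them once each in the order of increasing $j$. A lifted orbit thus defines a sequence $x\in\R^\Z$, by the rule that it meets $\Sigma_j$ at $\varsigma(x_j)+(j,0)$. We call the sequences that come from the Mather set {\it leaves}.

Distinct leaves are strictly ordered, and with $x$ also $(x_{j+q}-p)_{j\in\Z}$ is a leaf for all $p,q\in\Z$. Leaves are therefore {\it Birkhoff sequences}. Let $m$ be the invariant probability measure of the return map, which has no atoms, and let $\phi:\R\to\R$ be its distribution function. Then $\phi$ is continuous and nondecreasing, and $\phi(x+1)=\phi(x)+1$. By the invariance of $m$, there is a number $\omega$ such that
\begin{align}\label{phase}
\phi(x_j)=\phi(x_0)+j\omega\quad\mbox{for every leaf}\ x\, .
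\end{align}
Every real number occurs as $\phi(x_0)$ for some leaf. The sequence $x_j-j\omega$ is bounded, and $\rho(\mu_V)$ is a positive multiple of $(1,\omega)$.

\section{The periodic barrier}
We shall prove Theorem \ref{th1} by contradiction. Until that proof is complete, we assume the following for some $k\geq2$ and $r>0$:
\begin{itemize}
\item[{\bf N.}] If $\|V\|_{C^k}<r$, then the Mather set of $L-V$ contains no closed orbit.
\end{itemize}
In this section we draw the first consequences of {\bf N}. We then introduce a quantity that measures how far periodic orbits are from being minimizing.

\subsection{Persistent quasi-periodicity}\label{persistent}
Let $\M$ be the Mather set of $L$ and $M\subset\T^2$ its projection. We fix $\Sigma$, the basis of $\Z^2$ and $\omega$ as in Section \ref{birkhoffsection} for $V=0$, and we write $c:=c(0)$.

\begin{lemma}\label{constant}
If $\|V\|_{C^k}<r$, then $\rho(\mu_V)$ is a positive multiple of $(1,\omega)$. Moreover, $\frac{d}{dt}\big|_{t=0}\,c(V+tW)=\mu_V(W)$ for every potential $W$.
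\end{lemma}
\begin{proof}
The measures $\mu_V$ are supported in a fixed compact set, and limits of minimizing measures are minimizing. By uniqueness, $\mu_V$ depends continuously on $V$. The direction of $\rho(\mu_V)$ is thus continuous and always irrational, so it is constant. The second claim holds because $c(V+tW)-c(V)$ lies between $t\mu_V(W)$ and $t\mu_{V+tW}(W)$.
\end{proof}

\begin{lemma}\label{normalize}
We may assume that every complete orbit of $L$ that is calibrated by a dominated function lies in $\M$.
\end{lemma}
\begin{proof}
Choose a smooth $\chi\geq0$ that vanishes exactly on $M$, with $\|\chi\|_{C^k}<r/2$. Then $L+\chi$ satisfies {\bf N} with radius $r/2$, and it has the same $c$, $\mu_0$ and $\M$ as $L$. We show that it has the required property.

Let $u_0$ be dominated for $L$, let $u$ be dominated for $L+\chi$ and let $\gamma:\R\to\T^2$ be calibrated by $u$. The function $u-u_0$ is constant along the orbits in $\M$, and hence on $M$. Both limit sets of $\gamma$ carry a minimizing measure, so there are times $a_n\to-\infty$ and $b_n\to\infty$ at which $\gamma$ approaches $M$. It follows that
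$$\int_{a_n}^{b_n}\chi(\gamma)\,dt\leq(u-u_0)(\gamma(b_n))-(u-u_0)(\gamma(a_n))\to0\, .$$
Thus $\gamma$ lies in $M$, and $(\gamma,\dot\gamma)$ lies in $\M$ by Lemma \ref{graph}.
\end{proof}

\noindent By Proposition \ref{classical}(d), the function $\alpha$ has the nonzero gradient $\rho(\mu_0)$ at $0$. So $\alpha(\xi)=c-2\kappa$ for some $\xi\in\R^2$ and $\kappa>0$. After decreasing $r$, we obtain for $\|V\|_{C^k}<r$ that
\begin{align}\label{coercive}
A_V(\gamma)\geq\xi\cdot h+\kappa T
\end{align}
for every closed curve $\gamma$ of period $T$ and homology class $h\in\Z^2$.

For constant curves, (\ref{coercive}) says that $E(x,0)+V(x)\leq c(V)-\kappa$. The energy increases with positive derivative along rays in $v$. Therefore $(x,v)\mapsto(x,v/|v|)$ identifies the level $\{E+V=c(V)\}$ with the fixed manifold
$$\Sb:=\T^2\times S^1\, ,\quad\mbox{with projection}\ \pi:\Sb\to\T^2\, .$$
From now on we regard $\M$ as a subset of $\Sb$. The velocity becomes a map $v_V:\Sb\to\R^2\setminus\{0\}$, and (\ref{EL}) becomes a vector field $Y_V$ on $\Sb$. Both are smooth functions of the point of $\Sb$, of $c(V)-V(x)$ and of $dV(x)$. Writing $Y:=Y_0$, we thus have
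\begin{align}\label{fields}
\|Y_V-Y\|_{C^1}+\|v_V-v_0\|_{C^1}\leq C\|V\|_{C^2}\, .
\end{align}
By transversality and compactness, $\M$ has a neighborhood $\mathcal N\subset\Sb$ with the following properties, provided $\|V\|_{C^2}$ is small. Every complete orbit of $Y_V$ in $\mathcal N$ crosses the curves $\Sigma_j$ once each, in increasing order. The duration of each {\it transit} from $\Sigma_j$ to $\Sigma_{j+1}$ lies in $[1/C,C]$ and is a $C$-Lipschitz function of its initial point in $\Sb$.

\subsection{Definition and properties of the barrier}
We shall use coprime integers $p$ and $q>0$ for which
\begin{align}\label{pq}
\frac1{2q}\leq|q\omega-p|\leq\frac6q\, .
\end{align}
These exist with $q$ arbitrarily large, for every irrational $\omega$. Indeed, if $p_n/q_n$ are the convergents of $\omega$, then the numbers $q_n\omega-p_n$ alternate in sign and have modulus between $1/2q_{n+1}$ and $1/q_{n+1}$. So one may take $(q,p)=2(q_{n+1},p_{n+1})-(q_n,p_n)$. From here on $q$ is large and runs through this sequence, and constants do not depend on $q$.

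\begin{definition}
The {\it periodic barrier} $D_q(V)$ is the infimum of $A_V(\gamma)$ over all closed curves $\gamma$, of any period, in the homology class $h:=(q,p)$.
\end{definition}

\noindent Clearly $D_q(V)\geq0$. By (\ref{coercive}) and superlinearity, closed curves of class $h$ with bounded action have periods bounded away from $0$ and $\infty$. Hence $D_q$ is continuous in $V$, and by Tonelli's theorem the infimum is attained. A minimizer is a periodic solution of (\ref{EL}). It satisfies $E+V=c(V)$, because its period is free.

\section{Two fundamental estimates}
The first aim of this section is to bound $D_q(0)$. We then use this bound to find a potential for which a periodic orbit and the minimizing measure have nearly the same projection to $\T^2$.

\subsection{Near-periodicity and the cost of closing}
The following is the form of the near-periodicity theorem of \cite{MR} (Theorem 4.1) that we need. Its proof is short because we do not have to locate $i_0$.

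\begin{lemma}\label{nearper}
For every leaf $x$ of $\M$ and every integer $\ell\geq1$, there is an $i_0\in\Z$ with
$$\sum_{j=i_0}^{i_0+\ell-1}|x_{j+q}-p-x_j|\leq\frac{7\ell}q\, .$$
\end{lemma}
\begin{proof}
By the Birkhoff property, the numbers $z_j:=x_{j+q}-p-x_j$ all have the same sign. Since $x_j-j\omega$ is bounded, $\sum_{j=0}^{n-1}z_j=n(q\omega-p)+O(q)$. Thus the mean of $|z_j|$ is at most $6/q$, and the pigeonhole principle gives the result.
\end{proof}

\noindent Exchanging an orbit with its translate within one transit would cost an action of order $q^{-2}$. A gradual exchange is cheaper, because the difference of the two orbits is almost a Jacobi field.

\begin{theorem}\label{closing}
There is a constant $C_1$ such that $D_q(0)\leq C_1q^{-9/4}$.
\end{theorem}
\begin{proof}
{\bf Step 1.} Let $\Gamma:\R\to\R^2$ be a lifted orbit in $\M$, let $x$ be its leaf and let $t_j$ be the time at which it crosses $\Sigma_j$. Take $\ell:=\lceil q^{1/4}\rceil$, let $i_0$ and $z_j$ be as in Lemma \ref{nearper}, and put $I:=[t_{i_0},t_{i_0+\ell}]$. Let $\theta$ be the piecewise affine function with $\theta(t_j)=t_{j+q}$ and define
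$$w(t):=\Gamma(\theta(t))-h-\Gamma(t)\, .$$
Then $\Gamma+w$ is a reparametrized orbit in $\M$. By Lemma \ref{graph}, the two orbits cross $\Sigma_j$ at points of $\Sb$ that are at most $C|z_j|$ apart. Their next transit times therefore differ by at most $C|z_j|$ as well. Hence
\begin{align}\label{wbound}
|w|+|\dot w|\leq C|z_j|\quad\mbox{on}\ [t_j,t_{j+1}]\subset I\, .
\end{align}
At least half of the $\ell$ transits in $I$ have $|z_j|\leq14/q$. So there is a piecewise affine $\psi:I\to[0,1]$ that increases from $0$ to $1$, satisfies $|\dot\psi|\leq C/\ell$, and is constant on each of the other transits.

{\bf Step 2.} To remove the dependence on parametrization, we use the Maupertuis integrand
$$G(x,v):=\min_{\tau>0}\,\tau\big(L(x,v/\tau)+c\big)\quad\mbox{for}\ v\neq0\, .$$
The minimum is attained where $E(x,v/\tau)=c$, so $G$ is smooth. Let us write $[\gamma]:=(\gamma,\dot\gamma)$ and $\mathcal G(\gamma):=\int_IG([\gamma])\,dt$. Then $\mathcal G(\gamma)$ is the action of the reparametrization of $\gamma$ with energy $c$. Both $\Gamma$ and $\Gamma+w$ are calibrated up to parametrization, so they minimize $\mathcal G$ with fixed endpoints. We estimate the cost of exchanging them,
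$$J:=\mathcal G(\Gamma+\psi w)+\mathcal G(\Gamma+(1-\psi)w)-\mathcal G(\Gamma)-\mathcal G(\Gamma+w)\, .$$
By (\ref{wbound}), all these curves have velocities bounded away from zero, and
$$R:=\int_I|[w]|^3\,dt\leq C(\ell/q)^3\, .$$
Let $G''$ be the Hessian of $G$ along $[\Gamma]$. Taylor's formula gives
$$J=-\int_IG''\big([\psi w],[(1-\psi)w]\big)\,dt+O(R)\, .$$
Because $[fw]=f[w]+\dot f\,(0,w)$ for scalar functions $f$, we have Jacobi's identity
$$-G''\big([\psi w],[(1-\psi)w]\big)=\dot\psi^2\,\p_v^2G(w,w)-G''\big([w],[\psi(1-\psi)w]\big)\, .$$
The variation $\psi(1-\psi)w$ vanishes at the endpoints of $I$. So the derivative of $\mathcal G$ in this direction is zero both at $\Gamma$ and at $\Gamma+w$. Subtracting these two equations shows that the integral of the last term above is $O(R)$. We conclude that
$$J\leq C\int_I\dot\psi^2|w|^2\,dt+CR\leq C\Big(\frac1{\ell q^2}+\frac{\ell^3}{q^3}\Big)\leq C_1q^{-9/4}\, .$$

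{\bf Step 3.} Fix a dominated function and reparametrize all curves to have energy $c$. The curves $\Gamma+\psi w$ and $\Gamma+(1-\psi)w$ together have the same initial points and the same final points as $\Gamma$ and $\Gamma+w$. Hence their defects add up to $J$, and each defect is at most $J$. The curve $\Gamma+(1-\psi)w$ runs from $\Gamma(t_{i_0+q})-h$ to $\Gamma(t_{i_0+\ell})$. Since $\ell\leq q$, we can continue it along $\Gamma$ up to $\Gamma(t_{i_0+q})$, which adds no defect. The result is a closed curve of class $h$ with action at most $J$.
\end{proof}

\subsection{A comparison of periodic and quasi-periodic minimizers}
For a distribution $\nu$ on $\Sb$ we write $\|\nu\|_{-n}:=\sup\{|\nu(F)|:\|F\|_{C^n}\leq1\}$. Potentials are regarded as functions on $\Sb$. The point of the next theorem is that the errors in (i) and (ii) are smaller, by a power of $q$, than the lower bound in (iii).

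\begin{theorem}\label{comparison}
There are signed measures $\nu_q$ on $\Sb$, of total variation at most $2$, such that
\begin{itemize}
\item[(i)] $|\nu_q(W)|\leq Cq^{-17/8}\|W\|_{C^k}$ for all $W\in C^\infty(\T^2)$;
\item[(ii)] $|\nu_q(YF)|\leq Cq^{-17/8}\|F\|_{C^2}$ for all $F\in C^\infty(\Sb)$;
\item[(iii)] $\|\nu_q\|_{-n}\geq q^{-2}/C_n$ for every $n$;
\item[(iv)] ${\rm dist}(z,z')\leq C({\rm dist}(\pi z,\pi z')+1/q)$ for all $z,z'\in\supp\nu_q$;
\item[(v)] every neighborhood of $\M$ contains $\supp\nu_q$ when $q$ is large.
\end{itemize}
\end{theorem}
\begin{proof}
{\bf Step 1.} We select a potential in the manner of Ekeland's variational principle \cite{Ekeland}. Choose a degree so large that the Fej\'er mean $\widetilde W$ of this degree satisfies $\|W-\widetilde W\|_{C^0}\leq q^{-3}\|W\|_{C^1}$ for all $W$. Recall that $\|\widetilde W\|_{C^k}\leq\|W\|_{C^k}$. Let $\mathcal P$ be the space of real trigonometric polynomials of at most this degree, and let $V$ minimize
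$$D_q(V)+C_1q^{-9/8}\|V\|_{C^k}$$
over the compact ball $\{V\in\mathcal P:\|V\|_{C^k}\leq2q^{-9/8}\}$. Comparing with $V=0$ and using Theorem \ref{closing}, we find
\begin{align}\label{Vsmall}
\|V\|_{C^k}\leq q^{-9/8}\quad\mbox{and}\quad D_q(V)\leq C_1q^{-9/4}\, .
\end{align}
In particular, $V$ is an interior point of the ball. Let $\gamma$ be a periodic orbit that realizes $D_q(V)$. Its speed is bounded, so its period $T$ is at least $q/C$, and by (\ref{coercive}) also $T\leq Cq$. Let $\mu_\gamma$ be the invariant probability measure on this orbit, and define
$$\nu_q:=\mu_\gamma-\mu_V\, .$$
For $W\in\mathcal P$ and small $t$ of either sign,
\begin{align*}
-C_1q^{-9/8}|t|\,\|W\|_{C^k}&\leq D_q(V+tW)-D_q(V)\\
&\leq T\big(c(V+tW)-c(V)-t\mu_\gamma(W)\big)\, .
\end{align*}
By Lemma \ref{constant}, the right hand side is $-Tt\,\nu_q(W)+o(t)$. This proves (i) for $W\in\mathcal P$. The general case follows by passing to $\widetilde W$.

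{\bf Step 2.} Let $u_q$ be dominated for $L-V$. It calibrates the orbits in $\supp\mu_V$, and every segment of $\gamma$ of duration at most $T$ has defect at most $D_q(V)$. So (iv) follows from Lemma \ref{graph} and (\ref{Vsmall}).

Suppose that $z_q\in\supp\nu_q$ converges to $z$ along a subsequence. After adding constants and passing to a further subsequence, $u_q$ converges to a dominated function for $L$. This function calibrates the complete orbit of $z$, because $T\to\infty$ and $D_q(V)\to0$. By Lemma \ref{normalize} we have $z\in\M$, which proves (v). In particular, $\supp\nu_q\subset\mathcal N$ for large $q$.

{\bf Step 3.} We next show that $\gamma$ is equidistributed among the leaves of $\mu_V$. The construction of Section \ref{birkhoffsection} applies to $\mu_V$ with our fixed curve $\Sigma$. It yields $m$ and $\phi$ satisfying (\ref{phase}), with the same $\omega$ by Lemma \ref{constant}. A lift of $\gamma$ defines a sequence $y$ with $y_{j+q}=y_j+p$. Put $\beta_j:=\phi(y_j)-j\omega$. We claim that $\beta_j$ lies in the closed interval between $\beta_0$ and $\beta_q$ for $0<j<q$.

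If not, choose a leaf $x$ for which $\phi(x_0)$ strictly separates $\beta_j$ from that interval. Then $y_j-x_j$ has the sign opposite to that of $y_0-x_0$ and $y_q-x_q$. So the two lifted orbits meet between $\Sigma_0$ and $\Sigma_j$, and again between $\Sigma_j$ and $\Sigma_q$. The arc of $\gamma$ between these points is shorter than a period. As $\gamma$ realizes $D_q(V)$, the action of this arc is at most that of the corresponding arc of the leaf. Substituting it into the leaf therefore gives a calibrated curve, which must solve (\ref{EL}). By uniqueness of solutions the leaf coincides with $\gamma$. This is impossible, and the claim follows.

Since $|\beta_q-\beta_0|=|q\omega-p|\leq6/q$, we obtain
$$|\phi(y_j)-\phi(y_0)-jp/q|\leq12/q\quad\mbox{for}\ 0\leq j<q\, .$$
As $p$ and $q$ are coprime, the number of these $y_j$ in any arc $\Delta\subset\R/\Z$ is $q\,m(\Delta)+O(1)$. Integration by parts now gives the Denjoy-Koksma type inequality
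\begin{align}\label{koksma}
\Big|\frac1q\sum_{j=0}^{q-1}f(y_j)-\int f\,dm\Big|\leq\frac Cq\,{\rm Lip}(f)\quad\mbox{for}\ f:\R/\Z\to\R\, .
\end{align}

{\bf Step 4.} Let $\|F\|_{C^1}\leq1$. For $z\in\supp\nu_q$ above $\Sigma$, let $\widehat F(z)$ be the integral of $F$ along the transit that starts at $z$. This is a $C$-Lipschitz function of $z$. Identifying $\Sigma$ with $\R/\Z$, define
$$f(x):=\inf_z\big(\widehat F(z)+C'{\rm dist}(x,\pi z)\big)\, .$$
The function $f$ is $C'$-Lipschitz. For a large constant $C'$, property (iv) gives $|\widehat F-f\circ\pi|\leq C/q$. Hence (\ref{koksma}) shows that $(T/q)\mu_\gamma(F)=\tau\mu_V(F)+O(1/q)$, where $\tau\in[1/C,C]$ is the mean transit time of $\mu_V$. The choice $F=1$ gives $T/q=\tau+O(1/q)$, and therefore
\begin{align}\label{wasserstein}
\|\nu_q\|_{-1}\leq C/q\, .
\end{align}

{\bf Step 5.} Both $\mu_\gamma$ and $\mu_V$ are invariant under $Y_V$, so $\nu_q(YF)=\nu_q((Y-Y_V)F)$. Thus (ii) follows from (\ref{fields}), (\ref{Vsmall}) and (\ref{wasserstein}).

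Finally, consider $F_V:=(-\omega,1)\cdot v_V$. We have $\mu_V(F_V)=0$ by Lemma \ref{constant}, whereas $\mu_\gamma(F_V)=(p-q\omega)/T$. The same three estimates, together with (\ref{pq}), give
$$|\nu_q(F_0)|\geq|\nu_q(F_V)|-Cq^{-17/8}\geq q^{-2}/C\, .$$
Because $F_0$ is a fixed smooth function, this proves (iii).
\end{proof}

\section{Smoothness of the Mather set}
We now extract a limit from the measures $\nu_q$ and use it to show that $\M$ is a smooth torus.

We work in local charts. By (v), we can cover $M$ by finitely many open discs $U$ with the following property. After a rotation of the coordinates in $U$, all directions in $\M$ and in $\supp\nu_q$ above $U$ are positive multiples of vectors $(1,s)$ with $|s|\leq1/2$. In the coordinates $(x,s)$ we have
$$Y=a(x,s)(\p_{x_1}+s\,\p_{x_2})+b(x,s)\p_s\quad\mbox{with}\ a>0\, .$$
By a {\it test function} we mean a smooth function on $U\times[-2,2]$ with compact support. Before pairing it with a distribution, we multiply it by a fixed cutoff in $s$ that equals $1$ for $|s|\leq3/4$ and is supported in $|s|<1$. This cutoff equals $1$ near all the supports involved, so we omit it from the notation.

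The following lemma says that a test function that oscillates rapidly in $x$ is almost the sum of a potential and a derivative along $Y$. The division by the symbol of $Y$ is akin to that in velocity averaging lemmas \cite{GLPS}.

\begin{lemma}\label{division}
For every test function $F$ and all integers $n,l\geq0$, there is a $C$ such that
$$|\nu_q(e^{i\lambda\cdot x}F)|\leq Cq^{-17/8}(1+|\lambda|)^k+C(1+|\lambda|)^{-l}\|\nu_q\|_{-n}\quad\mbox{for all}\ \lambda\in\R^2\, .$$
\end{lemma}
\begin{proof}
We may assume that $|\lambda|\geq1$. Put $e:=\lambda/|\lambda|$. We first write
$$F(x,s)=W(x)+a(x,s)(e_1+e_2s)Q(x,s)\, .$$
If $|e_1|\leq2|e_2|$, we work on $|s|\leq2$ and take $W(x):=F(x,-e_1/e_2)$. Otherwise we work on $|s|\leq1$, where $e_1+e_2s$ is bounded away from zero, and we take $W:=0$. In both cases, all derivatives of $W$ and $Q$ are bounded uniformly in $e$, and the support in $x$ does not grow. It follows that
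$$e^{i\lambda\cdot x}F=e^{i\lambda\cdot x}W+\frac1{i|\lambda|}Y(e^{i\lambda\cdot x}Q)-\frac1{i|\lambda|}e^{i\lambda\cdot x}YQ\, .$$
We apply the same decomposition to $YQ$, and so on. After $n+l$ steps,
$$e^{i\lambda\cdot x}F=e^{i\lambda\cdot x}W_\lambda+Y(e^{i\lambda\cdot x}Q_\lambda)+|\lambda|^{-n-l}e^{i\lambda\cdot x}R_\lambda\, ,$$
where $W_\lambda=W_\lambda(x)$, $Q_\lambda$ and $R_\lambda$ are bounded in $C^\infty$ uniformly in $\lambda$. The first term is estimated by (i) and the second by (ii). The third has $C^n$-norm at most $C|\lambda|^{-l}$.
\end{proof}

\noindent Since $\nu_q$ is supported close to a graph, this control in $x$ also rules out oscillations in $s$.

\begin{proposition}\label{limit}
Let $N:=16(k+2)$. There is a real distribution $\nu\neq0$ on $\Sb$, of order at most $N$ and supported in $\M$, with the following property. For every test function $F$, the function $\lambda\mapsto\nu(e^{i\lambda\cdot x}F)$ decays faster than any power of $|\lambda|$.
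\end{proposition}
\begin{proof}
The main step is the reverse inequality
\begin{align}\label{reverse}
\|\nu_q\|_{-N}\leq C\|\nu_q\|_{-N-1}\, .
\end{align}
By a fixed partition of unity, it suffices to estimate $\nu_q(F)$ for test functions with $\|F\|_{C^N}\leq1$ that are supported above a fixed compact subset of $U$. Fix $\chi\in C_c^\infty(U)$ equal to $1$ near this subset.

Let $\delta:=q^{-2/N}\geq1/q$, and take a partition of unity $\chi_i(x)$ by dilating a fixed periodic one to the scale $\delta$. If $\supp\nu_q$ has a point above $\supp\chi_i$, let $F_i$ be the Taylor polynomial of $F$ of degree $N-1$ at such a point. Otherwise let $F_i:=0$. By (iv), we have $|F-F_i|\leq C\delta^N$ on the part of $\supp\nu_q$ above $\supp\chi_i$. Collecting the powers of $s$ in $\sum_i\chi_iF_i$, we get
$$F(x,s)=\sum_{j<N}c_j(x)\chi(x)s^j+O(\delta^N)\quad\mbox{on}\ \supp\nu_q\, .$$
The coefficients are supported in a fixed bounded set and satisfy $\|c_j\|_{C^l}\leq C_l\delta^{-l}$ for every $l$. Their Fourier transforms are therefore bounded by $C(1+\delta|\lambda|)^{-k-3}$. We now write $c_j$ as a Fourier integral and apply Lemma \ref{division} to the fixed test functions $\chi s^j$, with $n=N+1$ and $l=3$. This gives
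$$|\nu_q(F)|\leq C\big(q^{-17/8}\delta^{-k-2}+\|\nu_q\|_{-N-1}+\delta^N\big)=C\big(2q^{-2}+\|\nu_q\|_{-N-1}\big)\, ,$$
and (\ref{reverse}) follows from (iii).

The dual of $C^N(\Sb)$ embeds compactly into the dual of $C^{N+1}(\Sb)$. So by (\ref{reverse}), a subsequence of $\nu_q/\|\nu_q\|_{-N-1}$ converges to a distribution $\nu$ with $\|\nu\|_{-N-1}=1$ and $\|\nu\|_{-N}<\infty$. It is supported in $\M$ by (v). After division by $\|\nu_q\|_{-N-1}$, the first term in Lemma \ref{division} is $O(q^{-1/8})$ for each fixed $\lambda$, by (iii). Passing to the limit proves the decay.
\end{proof}

\begin{theorem}\label{smooth}
Under assumption {\bf N}, we have $M=\T^2$, and $\M$ is the graph of a $C^\infty$ vector field.
\end{theorem}
\begin{proof}
Choose one of the discs $U$ above which $\nu$ is nonzero. Let $g:U\to[-1/2,1/2]$ be a Lipschitz function whose graph $s=g(x)$ contains the part of $\M$ above $U$. By Proposition \ref{limit}, there are functions $m_j\in C^\infty(U)$ such that
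$$\nu(\chi s^j)=\int\chi\,m_j\,dx\quad\mbox{for all}\ \chi\in C^\infty_c(U)\ \mbox{and}\ j\geq0\, .$$
These moments vanish on $U\setminus M$. They are not all zero, because test functions can be approximated in $C^N$ by ones that are polynomial in $s$. Define the smooth functions
$$\Phi_n(x,y):=\sum_{j=0}^n\binom nj(-y)^{n-j}m_j(x)\, ,\quad\mbox{so that}\quad\nu\big(\chi\,(s-y)^n\big)=\int\chi(x)\Phi_n(x,y)\,dx\, .$$
We claim that $\Phi_n(x,g(x))=0$ for all $x\in U$ and $n\geq N+3$. To see this, let $\chi_\varepsilon$ be a standard mollifier of radius $\varepsilon$ around $x$. Above its support, $\nu$ is supported in $|s-g(x)|\leq C\varepsilon$. So we may multiply $\chi_\varepsilon\,(s-g(x))^n$ by a cutoff in $s$ at the scale $\varepsilon$ without changing its pairing with $\nu$. The product has $C^N$-norm $O(\varepsilon^{n-N-2})$, and the claim follows as $\varepsilon\to0$.

The functions $\Phi_n(x,g(x))$ determine the moments by a triangular system. Hence there is a largest $n$ for which $\Phi_n(x_0,g(x_0))\neq0$ at some point $x_0\in U$. By continuity, a neighborhood of $x_0$ is contained in $M$. Moreover,
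$$\Phi_{n+1}(x,g(x))\equiv0\quad\mbox{and}\quad\p_y\Phi_{n+1}(x_0,g(x_0))=-(n+1)\Phi_n(x_0,g(x_0))\neq0\, .$$
By the implicit function theorem, $g$ is smooth near $x_0$.

Thus a nonempty relatively open subset of $\M$ is a smooth surface. Since $\M$ is a minimal set of a smooth flow, all of $\M$ is a smooth surface. The restriction of $\pi$ to $\M$ is bi-Lipschitz and hence a local diffeomorphism. So $M$ is open as well as closed, and the theorem follows.
\end{proof}

\section{Generic periodicity}
To reach a contradiction, it remains to change the rotation number of the smooth torus. We cannot assume that the flow on it is smoothly linearizable, because $\omega$ may be a Liouville number.

By Theorem \ref{smooth} and (\ref{taylor}), a dominated function $u$ for $L$ is smooth and solves $H(x,du)=c$. For $f\in C^\infty(\T^2)$ we define
$$V_f:=c-H(x,du+df)\quad\mbox{and}\quad X_f:=\p_PH(x,du+df)\, .$$
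The Fenchel inequality gives $L-V_f+c\geq(du+df)\cdot v$, with equality when $v=X_f(x)$. So the invariant measures of $X_f$ lift to minimizing measures of $L-V_f$. When $f$ is small in $C^{k+1}$, the potential $V_f$ is small in $C^k$, and $\Sigma$ is a global section for $X_f$.

\begin{proposition}\label{move}
There are functions $f$, arbitrarily small in $C^{k+1}$, for which the return map of $X_f$ to $\Sigma$ has a rotation number different from $\omega$.
\end{proposition}
\begin{proof}
For small $f$, write $X:=X_f$ and $A:=\p_P^2H(x,du+df)$. Let $X^\perp$ be the covector with $X^\perp\cdot v=\det(X,v)$, and put $B:=AX^\perp$. Then $X^\perp\cdot B>0$, so $X$ and $B$ form a frame. We write $[X,B]=b_1X+b_2B$ and define
$$\Theta_f:=2B(\dv X)-X(\dv B)+2b_1\dv X+b_2\dv B\, .$$

{\bf Step 1.} We show that $\Theta_f\not\equiv0$ for some arbitrarily small $f$. Fix a point $x_0$, put $\eta:=X_0^\perp(x_0)$ and let $f=tf_0$, where $f_0=\frac16(\eta\cdot(x-x_0))^3$ near $x_0$. The $2$-jet of $u+f$ at $x_0$ does not depend on $t$, and third derivatives enter only the first two terms of $\Theta_f$. At $x_0$, the term $X(\dv B)$ changes by a multiple of $\eta\cdot X=0$, while $B(\dv X)$ changes by $t(\eta\cdot B)(\eta\cdot A\eta)$. Therefore
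$$\Theta_{tf_0}(x_0)=\Theta_0(x_0)+2t(\eta\cdot A\eta)^2\, ,$$
which vanishes for only one value of $t$. We fix a small $f$ with $\Theta_f\not\equiv0$. We may assume that $X=X_f$ has rotation number $\omega$, since otherwise we are done.

{\bf Step 2.} We claim that there are $f_1,\zeta\in C^\infty(\T^2)$ such that
\begin{align}\label{positive}
Bf_1+X\zeta-\zeta\dv X>0\quad\mbox{on}\ \T^2\, .
\end{align}
If not, the Hahn-Banach theorem provides a probability measure $\sigma$ that annihilates all functions of this form. (It plays the role of an automorphic measure in the sense of \cite{DY}.) As a distribution, it satisfies
$$B\sigma=-\sigma\dv B\quad\mbox{and}\quad X\sigma=-2\sigma\dv X\, .$$
These equations express the gradient of $\sigma$ as a smooth multiple of $\sigma$. So $\sigma$ is a smooth function without zeros. They also give
$$\sigma\big(2B(\dv X)-X(\dv B)\big)=[X,B]\sigma=-\sigma(2b_1\dv X+b_2\dv B)\, .$$
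Hence $\Theta_f\equiv0$, which is false.

{\bf Step 3.} Choose a smooth vector field $Z$ with $\det(X,Z)=\zeta$. Let $X^t$ be the push-forward of $X_{f+tf_1}$ by the time-$t$ map of $Z$. Then $X^t=X+t(A\,df_1+[X,Z])+O(t^2)$, and therefore
$$\det(X,X^t)=t\,(Bf_1+X\zeta-\zeta\dv X)+O(t^2)\, .$$
By (\ref{positive}), this is positive for small $t>0$. So the orbits of $X^t$ cross those of $X$ always in the same direction, and the lifted return maps of the two fields are strictly ordered. The rotation number is strictly monotone at irrational values, see \cite{KH} (Section 11.1). Thus the rotation number of $X^t$, which equals that of $X_{f+tf_1}$, is not $\omega$.
\end{proof}

\noindent Proposition \ref{move} contradicts Lemma \ref{constant}. Assumption {\bf N} is therefore untenable, and this proves Theorem \ref{th1}.

To deduce Theorem \ref{th2}, recall that the Aubry set of $L-V$ is an invariant graph that contains the Mather set. Its projection consists of the points that lie on closed curves of period at least $1$ and arbitrarily small action. We use the following result of Ma\~n\'e \cite{Mane96,Mane97} and Contreras and Iturriaga \cite{CI}, see also \cite{CFR}.

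\begin{proposition}\label{hyperbolic}
If the Aubry set of a Tonelli Lagrangian is a single closed orbit, then there are arbitrarily $C^\infty$-small potentials that turn it into a single hyperbolic closed orbit. The potentials for which the Aubry set is a single hyperbolic closed orbit form an open subset of $C^2$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th2}]
Openness is contained in Proposition \ref{hyperbolic}. For density, it suffices to approximate a smooth potential $V_0$ in $C^k$ for each finite $k$. By Theorem \ref{th1}, applied to $L-V_0$, there is a smooth $V$ close to $V_0$ with a minimizing measure on a closed orbit. Let $\chi\geq0$ be smooth and small in $C^k$, and let it vanish exactly on the projection of this orbit. Then $c(V-\chi)=c(V)$, so that
$$A_{V-\chi}(\gamma)=A_V(\gamma)+\int\chi(\gamma)\,dt\, .$$
Both terms are nonnegative on closed curves. By superlinearity, the unit time segments of closed curves of bounded action are equicontinuous. So for such curves through a given point with $\chi>0$, the second term is bounded away from zero. Hence the Aubry set of $L-(V-\chi)$ is the closed orbit itself, and Proposition \ref{hyperbolic} completes the proof.
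\end{proof}

\begin{small}
\begin{thebibliography}{99}
\bibitem{Contreras} G. Contreras, {\it Proof of the $C^2$ Ma\~n\'e's conjecture on surfaces}, preprint (2024).
\bibitem{CFR} G. Contreras, A. Figalli and L. Rifford, {\it Generic hyperbolicity of Aubry sets on surfaces}, Invent. Math. {\bf 200} (2015), 201--261.
\bibitem{CI} G. Contreras and R. Iturriaga, {\it Convex Hamiltonians without conjugate points}, Ergodic Theory Dynam. Systems {\bf 19} (1999), 901--952.
\bibitem{CIbook} G. Contreras and R. Iturriaga, {\it Global minimizers of autonomous Lagrangians}, IMPA, Rio de Janeiro, 1999.
\bibitem{DY} R. Douady and J.-C. Yoccoz, {\it Nombre de rotation des diff\'eomorphismes du cercle et mesures automorphes}, Regul. Chaotic Dyn. {\bf 4} (1999).
\bibitem{Ekeland} I. Ekeland, {\it On the variational principle}, J. Math. Anal. Appl. {\bf 47} (1974), 324--353.
\bibitem{Fathi} A. Fathi, {\it Weak KAM theorem in Lagrangian dynamics}, lecture notes, 2008.
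\bibitem{FR} A. Figalli and L. Rifford, {\it Closing Aubry sets I} and {\it II}, Comm. Pure Appl. Math. {\bf 68} (2015), 210--285 and 345--412.
\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, {\it Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. {\bf 76} (1988), 110--125.
\bibitem{Jacobi} {\it Jacobi fields and Denjoy dynamics on Aubry--Mather sets}, arXiv:2612.10294 (2026).
\bibitem{KH} A. Katok and B. Hasselblatt, {\it Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.
\bibitem{Mane96} R. Ma\~n\'e, {\it Generic properties and problems of minimizing measures of Lagrangian systems}, Nonlinearity {\bf 9} (1996), 273--310.
\bibitem{Mane97} R. Ma\~n\'e, {\it Lagrangian flows: the dynamics of globally minimizing orbits}, Bol. Soc. Brasil. Mat. {\bf 28} (1997), 141--153.
\bibitem{Massart} D. Massart, {\it On Aubry sets and Mather's action functional}, Israel J. Math. {\bf 134} (2003), 157--171.
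\bibitem{Mather87} J. N. Mather, {\it Modulus of continuity for Peierls's barrier}, in: Periodic solutions of Hamiltonian systems and related topics, Reidel, 1987, 177--202.
\bibitem{Mather91} J. N. Mather, {\it Action minimizing invariant measures for positive definite Lagrangian systems}, Math. Z. {\bf 207} (1991), 169--207.
\bibitem{MR} B. Mramor and B. Rink, {\it Continuity of the Peierls barrier and robustness of laminations}, arXiv:1308.3073 (2013).
\bibitem{Wang} L. Wang, {\it Nondifferentiability on irrational invariant graphs of smooth area-preserving twist maps}, arXiv:2611.16294 (2026).
\end{thebibliography}
\end{small}

\end{document}
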